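\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Der}{\operatorname{Der}}

\begin{document}
\title[Automatic continuity in degree two]{Automatic continuity in degree two for von Neumann algebras and algebras of locally measurable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a von Neumann algebra with separable predual and without a finite type $I$ summand. We prove that the degree two counterpart of the automatic continuity of derivations is independent of ZFC. Under the Open Colouring Axiom every square-zero ring extension of $\M$ by $\M$ has a section which is additive and multiplicative on the unit ball up to a bounded error. Under the Continuum Hypothesis this fails for every such $\M$. For injective $\M$, in particular for $B(\ell^2)$, the vanishing of the purely algebraic Hochschild group $H^2(\M,\M)$ is independent of ZFC. We also show that the theorem on the innerness of derivations of the algebra $LS(\M)$ of locally measurable operators does not extend to degree two.
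\end{abstract}
\maketitle

\section{Introduction}

The basic theorem on derivations of a von Neumann algebra $\M$ has a purely algebraic statement: all of them are inner \cite{Sak}. No continuity is assumed, because continuity is automatic. The same is now known for the algebra $LS(\M)$ of locally measurable operators whenever $\M$ has no finite type $I$ summand. For properly infinite $\M$, Ber, Chilin and Sukochev \cite{BCS} proved that every derivation of $LS(\M)$ is continuous in the local measure topology, and in \cite{BCS2} they showed that continuous derivations are inner. The type $II_1$ case, known as the Ayupov--Kadison--Liu problem, was settled by Ber, Kudaybergenov and Sukochev \cite{BKS}. Thus the first Hochschild cohomology of both $\M$ and $LS(\M)$ vanishes. The choice of coefficients matters here: a free group factor has discontinuous derivations into the operators affiliated with $\M\overline{\otimes}\M^{op}$ \cite{HKSY}.

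In higher degrees the theory has been developed for cochains that are \emph{assumed} to be bounded. Their cohomology with coefficients in $\M$ vanishes for injective algebras \cite{KR,JKR}, for properly infinite algebras \cite{CES} and, by a recent preprint \cite{OAI} which resolves the Kadison--Ringrose conjecture, for all von Neumann algebras. These results do not say whether the assumption can be dropped, as it can in degree one. The first case to consider is the group $H^2(\M,\M)$ formed from arbitrary biadditive cocycles. It classifies the square-zero extensions of the ring $\M$ by the bimodule $\M$, that is, the first order deformations of this ring \cite{Ger}. To our knowledge it has not been determined even for $\M=B(\ell^2)$.

We show that the answer depends on the axioms of set theory. Call an extension \emph{bounded} if it has a section over the unit ball of $\M$ which is additive and multiplicative up to a bounded error. Every continuous cocycle defines a bounded extension. Let $\M$ have separable predual and no finite type $I$ summand. Our main results are the following.
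\begin{itemize}
\item[(1)] Under Todor\v{c}evi\'c's Open Colouring Axiom (OCA), every square-zero extension of $\M$ by $\M$ is bounded (Theorem \ref{main}). If $\M$ is injective, then $H^2(\M,\M)=0$ (Corollary \ref{vanish}).
\item[(2)] Under the Continuum Hypothesis (CH), every such $\M$ has an unbounded extension, so $H^2(\M,\M)\neq0$. If $\M$ is properly infinite or a McDuff factor of type $II_1$, then also $H^2(LS(\M),LS(\M))\neq 0$ (Theorem \ref{ch}).
\end{itemize}
Hence ZFC does not decide whether $B(\ell^2)$, the hyperfinite $II_1$ factor or an injective type $III$ factor has a non-trivial first order deformation as a ring. Without separability we obtain non-split extensions of $\M$ and of $LS(\M)$ in ZFC (Theorem \ref{zfc}). For complex-bilinear cocycles there is a further, elementary, source of cohomology, namely the derivations of the field $\mathbb{C}$. Under OCA it is the only source for injective factors (Corollary \ref{complex}).

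Two classical problems have answers of the same kind: Kaplansky's problem on homomorphisms of $C(K)$ \cite{DW}, and the problem of outer automorphisms of the Calkin algebra \cite{PW,Far}. We borrow several ideas from that circle of results. Colouring the branches of the binary tree goes back to Veli\v{c}kovi\'c \cite{Vel}. Our Lemma \ref{unif} is a variant, modulo bounded sequences instead of null sequences, of the lifting theorems of \cite{DFV,DV}. Lemma \ref{fd} is a linearized form of the Ulam stability of finite-dimensional $C^*$-algebras \cite{Far,MV}. The construction under CH follows the pattern of \cite{PW} and of the non-vanishing theorem for $\lim^1$ in \cite{MP}. Packing a sequence of operators into orthogonal corners is the method of \cite{BCS}, and Lemma \ref{pauli} is modelled on the non-extension argument of \cite{BKS}.

The proof of (1) has two parts. In Section 3 we use OCA to construct compatible sections over all countable subsets of the unit ball. We then show that they determine a multiplicative operation of passing to the limit in the extension, which yields a section over the whole ball. In Section 4 the same operation is used to split bounded extensions of injective algebras. Section 5 contains the non-split extensions, and Section 6 the consequences for factors.

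For von Neumann algebras we refer to \cite{Sak,Tak}, for locally measurable operators to \cite[\S2]{BCS}, and for set theory to \cite{FarB,Kec,Kun}.

\section{Preliminaries}

Let $\M$ be a von Neumann algebra with identity $\one$ and closed unit ball $\M_1$. We write $[x,y]=xy-yx$. If $\M$ is a factor of type $I$ or $III$, then $LS(\M)=\M$. If $\M$ is a factor of type $II$, we fix a faithful normal semifinite trace $\tau$ with $\tau(\one)\geq1$. Then $LS(\M)$ is the algebra $S(\M,\tau)$ of $\tau$-measurable operators, and the generalized singular values satisfy
$$\mu_{t+t'}(x+y)\leq\mu_t(x)+\mu_{t'}(y),\qquad \mu_t(axb)\leq\|a\|\,\|b\|\,\mu_t(x)$$
for $a,b\in\M$ \cite{FK}. Moreover, $\mu_t(u)=1$ for a unitary $u$ and $0<t<1$.

Most of the paper concerns algebras satisfying the following condition:
\begin{equation}\tag{$*$}
\M \text{ has separable predual and no finite type $I$ direct summand.}
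\end{equation}

If $\M$ has no finite type $I$ summand, then $\one$ is a sum of four equivalent orthogonal projections, and the corresponding corners again have no finite type $I$ summand. Iterating, we fix matrix units $e_{a,b}\in\M$, indexed by pairs of words of equal length in the alphabet $\{0,1,2,3\}$, such that
$$e_{\emptyset,\emptyset}=\one,\qquad e_{a,b}=\sum_{i=0}^3e_{ai,bi}.$$
Each $e_{a,a}$ has central support $\one$, and $e_{a,a}\sim\one$ if $\M$ is properly infinite.

Let $T$ be the tree of finite words in $\{0,1\}$. We identify a \emph{branch} $\theta\in\{0,1\}^{\mathbb N}$ with the set of its initial segments $\theta|k$, $k\geq0$. For $s\in T$ let $\bar s$ be the word $s$ followed by the letter $2$, and put
$$f_s=e_{\bar s,\bar s}.$$
The projections $f_s$, $s\in T$, are pairwise orthogonal.

Let $\mathcal A$ be $\M$ or $LS(\M)$, and let $X$ be one of these algebras regarded as an $\mathcal A$-bimodule. An \emph{extension of $\mathcal A$ by $X$} is a unital ring $E$ with a surjective homomorphism $q:E\to\mathcal A$ whose kernel has square zero and is identified with $X$ as a bimodule. Thus
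$$z\xi=q(z)\xi,\qquad \xi z=\xi q(z),\qquad \xi\xi'=0\qquad (z\in E,\ \xi,\xi'\in X).$$
The ring $E$ is automatically a $\mathbb Q$-algebra. An element of $q^{-1}(x)$ is a \emph{lift} of $x$. The extension \emph{splits} if there is a ring homomorphism $\pi:\mathcal A\to E$ with $q\pi=\mathrm{id}$.

By $H^n(\mathcal A,X)$ we denote the Hochschild cohomology of $\mathcal A$ as a $\mathbb Q$-algebra, so that cochains are arbitrary multiadditive maps. The group formed from arbitrary complex-multilinear maps is denoted by $H^n_{\mathbb C}(\mathcal A,X)$. A $2$-cocycle $\Phi$ defines the extension $\mathcal A\oplus X$ with the product
\begin{equation}\label{prod}
(x,\xi)(y,\eta)=(xy,\ x\eta+\xi y+\Phi(x,y)).
\end{equation}
In this way $H^2(\mathcal A,X)$ classifies the extensions, and zero corresponds to the split ones \cite{Hoch}. Likewise $H^2_{\mathbb C}(\mathcal A,X)$ classifies extensions of complex algebras. From now on derivations are assumed only to be additive.

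Let $E$ be an extension of $\M$ by $X=\M$. A \emph{section over} a set $C\subset\M_1$ is a map $\lambda:C\to E$ with $q\lambda=\mathrm{id}$. Its \emph{defect} is the supremum of the norms of the elements
$$\lambda(x+y)-\lambda(x)-\lambda(y),\qquad \lambda(xy)-\lambda(x)\lambda(y)$$
of $X$, taken over all $x,y\in C$ for which they are defined. The extension is \emph{bounded} if it has a section of finite defect over $\M_1$. If $\Phi$ is norm continuous, then $\lambda(x)=(x,0)$ is such a section for \eqref{prod}. Hence a cocycle which defines an unbounded extension is not cohomologous to a continuous one. We write $z=z'+O(1)$ if $z-z'$ belongs to $X$ and has norm bounded uniformly in the variables under discussion.

\begin{lemma}\label{lift}
Let $E$ be an extension of $\M$, and let $A\subset\M$ be the union of an increasing sequence of finite-dimensional semisimple unital $\mathbb Q$-subalgebras $A_n$. Then there is a unital homomorphism $\pi:A\to E$ with $q\pi=\mathrm{id}$.
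\end{lemma}
\begin{proof}
The algebras $A_n$ are separable, so their cohomology vanishes in positive degrees \cite{Hoch}. Hence each $A_n$ has a homomorphic lifting, and two such liftings differ by a map $[\xi,\cdot\,]$ with $\xi\in X$. Adding a map of this form, we can make the lifting of $A_{n+1}$ extend the lifting of $A_n$.
\end{proof}

\begin{lemma}\label{ore}
For every von Neumann algebra $\M$, restriction is an isomorphism of $H^n(LS(\M),LS(\M))$ onto $H^n(\M,LS(\M))$.
\end{lemma}
\begin{proof}
Put $\mathcal L=LS(\M)$. Each $x\in\mathcal L$ equals $ab^{-1}$, where $b=(\one+|x|)^{-1}$ and $a=xb$ belong to $\M$. Taking adjoints, we see that $\mathcal L$ is both a right and a left ring of fractions of $\M$. Therefore $\mathcal L$ is flat over $\M$ on both sides, and $\mathcal L\otimes_\M\mathcal L=\mathcal L$. Tensoring the bar resolution of $\M$ with $\mathcal L$ on both sides gives a free resolution of the $\mathcal L$-bimodule $\mathcal L$. The cochain complex computed from it is the Hochschild complex of $\M$ with coefficients in $\mathcal L$.
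\end{proof}

By a \emph{Pauli system} in $\M$ we mean a family of pairs $(\sigma_n,\rho_n)$ of self-adjoint unitaries such that $\sigma_n\rho_n=-\rho_n\sigma_n$ and members of different pairs commute. The algebra generated by the $e_{a,b}$ contains an infinite Pauli system.

\begin{lemma}\label{pauli}
Let $(\sigma_n,\rho_n)_{n\geq1}$ be a Pauli system in a factor $\M$ of type $II$, and let $y=\sum_nt_n\rho_n$, where $t_n\in\mathbb C$ and $|t_n|\leq2^{-n}$. If $D$ is a derivation into $LS(\M)$ whose domain contains $y$ and all $\sigma_n$, then
$$\mu_{2/5}\bigl(D(2t_n\rho_n)\bigr)\leq2\mu_{1/10}(D(y))+2\mu_{1/10}(D(\sigma_n)).$$
For any $\M$ and any such derivation into $\M$, the same inequality holds with the norm in place of the singular values.
\end{lemma}
\begin{proof}
We have $2t_n\rho_n=y-\sigma_ny\sigma_n$ and $\|y\|\leq1$. Hence
$$D(2t_n\rho_n)=D(y)-\sigma_nD(y)\sigma_n-D(\sigma_n)y\sigma_n-\sigma_nyD(\sigma_n).\qedhere$$
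\end{proof}

Finally we recall the set-theoretic axiom. For a space $\mathcal Y$, let $[\mathcal Y]^2$ be the set of its two-element subsets. A subset of $[\mathcal Y]^2$ is open if the corresponding symmetric subset of $\mathcal Y\times\mathcal Y$ is open. For distinct $\zeta,\zeta'\in\{0,1\}^{\mathbb N}$, let $\Delta(\zeta,\zeta')$ be the first place at which they differ. We use OCA in the following form, introduced by Farah and shown by Moore to be equivalent to the original one (\cite[\S5]{Moo}, \cite[Theorem 8.6.6]{FarB}).

\medskip
\noindent\textbf{OCA.} \emph{Let $\mathcal Y$ be a separable metrizable space and let $K_0\supset K_1\supset\cdots$ be open subsets of $[\mathcal Y]^2$. Then one of the following holds.}
\begin{itemize}
\item[(O1)] \emph{There are an uncountable set $Z\subset\{0,1\}^{\mathbb N}$ and an injection $h:Z\to\mathcal Y$ such that $\{h(\zeta),h(\zeta')\}\in K_{\Delta(\zeta,\zeta')}$ for all distinct $\zeta,\zeta'\in Z$.}
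\item[(O2)] \emph{$\mathcal Y=\bigcup_n\mathcal Y_n$, where $[\mathcal Y_n]^2\cap K_n=\emptyset$ for all $n$.}
\end{itemize}
If ZFC is consistent, then so are ZFC+OCA \cite{Tod} and ZFC+CH.

\section{Boundedness of extensions under the Open Colouring Axiom}

In this section $\M$ satisfies $(*)$ and $E$ is an extension of $\M$ by $X=\M$. The axiom enters only through the next lemma.

\begin{lemma}\label{unif}
Assume OCA. For $s\in T$ let $A_s$ be a countable set with a distinguished element $0$, and put $P=\prod_{s\in T}A_s$. Suppose that the maps $\Lambda_s:P\to\M$, $s\in T$, satisfy
\begin{equation}\label{coord}
\sup\{\|\Lambda_s(x)-\Lambda_s(y)\|:\ s\in T,\ x_s=y_s\}<\infty\quad\text{for all }x,y\in P.
\end{equation}
Then there are a branch $\theta$ and maps $\lambda_s:A_s\to\M$, $s\in\theta$, such that
$$\sup_{s\in\theta}\|\Lambda_s(x)-\lambda_s(x_s)\|<\infty\quad\text{for every }x\in P.$$
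\end{lemma}
\begin{proof}
Give $P$ the product of the discrete topologies. For a branch $\theta$, let $P_\theta$ be the Polish space of those $x\in P$ for which $x_s=0$ whenever $s\notin\theta$. Let $\{\varphi_m\}$ be a dense sequence in the unit ball of $\M_*$. The set $\mathcal Y=\{(\theta,x):x\in P_\theta\}$ becomes a separable metrizable space through the embedding
$$(\theta,x)\mapsto\bigl(\theta,\ x,\ (\varphi_m(\Lambda_s(x)))_{m,s}\bigr)\in\{0,1\}^{\mathbb N}\times P\times\mathbb C^{\mathbb N\times T}.$$
Let $K_n$ consist of the pairs $\{(\theta,x),(\theta',x')\}$ such that $\theta\neq\theta'$, the points $x$ and $x'$ agree on the finite set $\theta\cap\theta'$, and
$$\|\Lambda_s(x)-\Lambda_s(x')\|>n\quad\text{for some }s\in\theta\cap\theta'.$$
These sets decrease, and they are open because $\|\cdot\|=\sup_m|\varphi_m(\cdot)|$.

Suppose that (O1) holds, and write $h(\zeta)=(\theta_\zeta,x^\zeta)$. Any two of the points $x^\zeta$ agree on the common part of their branches. Hence a single $z\in P$ agrees with every $x^\zeta$ on $\theta_\zeta$. By \eqref{coord}, there is an integer $N$ such that
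$$\sup_{s\in\theta_\zeta}\|\Lambda_s(x^\zeta)-\Lambda_s(z)\|\leq N$$
for uncountably many $\zeta$. Two of these $\zeta$ satisfy $\Delta(\zeta,\zeta')\geq2N$, and then $\{h(\zeta),h(\zeta')\}\notin K_{\Delta(\zeta,\zeta')}$. This is a contradiction, so (O2) holds.

By the Baire category theorem, for each $\theta$ there are an integer $n$ and a cylinder $U_\theta\subset P_\theta$ such that the set
$$Y_\theta=\{x\in U_\theta:(\theta,x)\in\mathcal Y_n\}$$
is non-meagre in every non-empty open subset of $U_\theta$. The cylinder is given by prescribing the coordinates $\theta|0,\dots,\theta|l$ for some $l$. There is an uncountable set $\Theta$ of branches for which $n$, the word $\theta|l$ and the prescribed coordinates are the same. Fix a non-isolated point $\theta$ of $\Theta$, and write $U=U_\theta$, $Y=Y_\theta$.

For $s\in\theta$ choose $\theta'\in\Theta\setminus\{\theta\}$ with $s\in\theta'$. Since $Y_{\theta'}$ is dense in $U_{\theta'}$, for each $y\in U$ there is $x'\in Y_{\theta'}$ which agrees with $y$ on $\theta\cap\theta'$. Choose $x'$ so that it depends only on the restriction of $y$ to $\theta\cap\theta'$, and put $G_s(y)=\Lambda_s(x')$. The map $G_s:U\to\M$ is locally constant. As $[\mathcal Y_n]^2\cap K_n=\emptyset$, we have
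\begin{equation}\label{G}
\|\Lambda_s(y)-G_s(y)\|\leq n\qquad(y\in Y,\ s\in\theta).
\end{equation}

Consider the open subsets
$$O_N=\{(y,y'):\ y_s=y'_s\text{ and }\|G_s(y)-G_s(y')\|>N\text{ for some }s\in\theta\}$$
of $U\times U$. By \eqref{coord} and \eqref{G}, the set $\bigcap_NO_N$ is disjoint from $Y\times Y$. By the Kuratowski--Ulam theorem \cite[8.41]{Kec}, every comeagre subset of $U\times U$ meets $Y\times Y$. Hence some $O_N$ is not dense, and there are non-empty cylinders $V,V'\subset U$ with $(V\times V')\cap O_N=\emptyset$.

Let $F\subset\theta$ be the finite set of coordinates prescribed by $V'$. For $s\in\theta\setminus F$ and $c\in A_s$, choose $y'\in V'$ with $y'_s=c$ and put $\lambda_s(c)=G_s(y')$. For $s\in F$ put $\lambda_s=0$. Then
$$\|\Lambda_s(y)-\lambda_s(y_s)\|\leq n+N\qquad(y\in Y\cap V,\ s\in\theta\setminus F).$$
Now let $x\in P$, and suppose that $\|\Lambda_s(x)-\lambda_s(x_s)\|\to\infty$ along an infinite set $I\subset\theta$. The points of $V$ which agree with $x$ at infinitely many $s\in I$ form a comeagre subset of $V$. One of them, $y$, belongs to $Y$. The pair $x,y$ contradicts \eqref{coord}.
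\end{proof}

Denote by $\mathfrak C$ the collection of all sets $B\cap\M_1$, where $B$ is a countable $\mathbb Q$-subalgebra of $\M$ containing all $e_{a,b}$. Every countable subset of $\M_1$ is contained in a member of $\mathfrak C$. A \emph{coherent family} is a family of sections $\lambda_C$ over the sets $C\in\mathfrak C$, each of finite defect, such that $\lambda_{C'}-\lambda_C$ is bounded on $C$ whenever $C\subset C'$. No uniformity in $C$ or $C'$ is required.

\begin{proposition}\label{coh}
Assume OCA. Then $E$ has a coherent family of sections.
\end{proposition}
\begin{proof}
Fix a lift $\tilde x$ of every $x\in\M$. By Lemma \ref{lift} we may assume that the $\tilde e_{a,b}$ satisfy the same algebraic relations as the $e_{a,b}$. Since $1-\tilde f_s$ is an idempotent and $X^2=0$,
\begin{equation}\label{insert}
zz'=z\tilde f_sz'\quad\text{whenever}\quad q(z)=q(z)f_s\ \text{ and }\ q(z')=f_sq(z').
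\end{equation}
Let $\mathcal D\subset\M$ be the algebra of all bounded sums $x=\sum_{s\in T}x_s$ with $x_s\in f_s\M f_s$. For $x\in\mathcal D$ put $\Lambda_s(x)=\tilde f_s\tilde x\tilde f_s$. This is a lift of $x_s$. For fixed $x,y\in\mathcal D$, the differences $\widetilde{x+y}-\tilde x-\tilde y$ and $\widetilde{xy}-\tilde x\tilde y$ are fixed elements of $X$. Using \eqref{insert}, we get, uniformly in $s$,
\begin{equation}\label{hom}
\begin{split}
\Lambda_s(x+y)&=\Lambda_s(x)+\Lambda_s(y)+O(1),\\
\Lambda_s(xy)&=\Lambda_s(x)\Lambda_s(y)+O(1).
\end{split}
\end{equation}
Let $p$ be the sum of those $f_s$ for which $x_s\neq y_s$. Then $x-y=(x-y)p$, and $\Lambda_s(x-y)\Lambda_s(p)\in X^2=0$ whenever $x_s=y_s$. By \eqref{hom}, $\Lambda_s(x)=\Lambda_s(y)+O(1)$ uniformly over these $s$.

Fix $C\in\mathfrak C$ and put $C_s=C\cap f_s\M f_s$. Lemma \ref{unif} applies to the sets $A_s=C_s$ and the maps $x\mapsto\Lambda_s(x)-\widetilde{x_s}$. It gives a branch $\theta$ and sections $\lambda_k$ over $C_{s_k}$, where $s_k=\theta|k$, such that
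\begin{equation}\label{pf}
\sup_k\|\Lambda_{s_k}(x)-\lambda_k(x_{s_k})\|<\infty
\end{equation}
for every $x\in\mathcal D$ with all $x_s\in C$.

For all large $k$ the section $\lambda_k$ has finite defect. Otherwise, for infinitely many $k$ we could choose $c_k,c_k'\in C_{s_k}$ at which the additive error (or, for infinitely many $k$, the multiplicative error) of $\lambda_k$ exceeds $k$. The elements $x=\sum c_k$ and $y=\sum c'_k$ would contradict \eqref{hom} and \eqref{pf}.

We transfer $\lambda_k$ to the whole of $C$. Let $s=s_k$. For words $a,b$ of length $k+1$ and $c\in C$, put $c_{ab}=e_{\bar s,a}\,c\,e_{b,\bar s}\in C_s$ and
$$\nu_k(c)=\sum_{a,b}\tilde e_{a,\bar s}\,\lambda_k(c_{ab})\,\tilde e_{\bar s,b}.$$
This is a section over $C$. By \eqref{insert},
$$\nu_k(c)\nu_k(c')=\sum_{a,b}\tilde e_{a,\bar s}\Bigl(\sum_m\lambda_k(c_{am})\lambda_k(c'_{mb})\Bigr)\tilde e_{\bar s,b}.$$
All partial sums of $\sum_mc_{am}c'_{mb}=(cc')_{ab}$ lie in $C_s$. Hence $\nu_k$ has finite defect whenever $\lambda_k$ does.

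Now let $C\subset C'\in\mathfrak C$, and let $\theta',\lambda'_k,\nu'_k$ be the objects constructed for $C'$. We claim that
\begin{equation}\label{claim}
\nu'_{k+1}-\nu_k\ \text{ is bounded on $C$ for all large }k.
\end{equation}
Put $t_k=\theta'|(k+1)$. For $i\in\{0,1,2,3\}$ let
$$u_{k,i}=e_{\bar t_k,\,\bar s_ki}\in f_{t_k}\M f_{s_k},\qquad U_i=\sum_ku_{k,i}\in\M.$$
The elements
$$v_{k,i}=\tilde f_{t_k}\widetilde{U_i}\tilde f_{s_k},\qquad w_{k,i}=\tilde f_{s_k}\widetilde{U_i^*}\tilde f_{t_k}$$
are lifts of $u_{k,i}$ and $u_{k,i}^*$. Take any $c_k\in C_{s_k}$ and put $x=\sum_kc_k$. Then $U_ixU_j^*=\sum_ku_{k,i}c_ku_{k,j}^*$ belongs to $\mathcal D$ and has entries in $C'$. By \eqref{insert},
$$\Lambda_{t_k}(U_ixU_j^*)=v_{k,i}\Lambda_{s_k}(x)w_{k,j}+O(1)$$
uniformly in $k$. Applying \eqref{pf} to $C$ and to $C'$, we find that
$$\lambda'_{k+1}(u_{k,i}c_ku_{k,j}^*)-v_{k,i}\lambda_k(c_k)w_{k,j}$$
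is bounded in $k$. The $c_k$ were arbitrary. Hence, for every sufficiently large $k$ and all $i,j$, this expression is a bounded function of $c_k\in C_{s_k}$.

Fix such a $k$, and write $s=s_k$, $t=t_k$. We have $e_{\bar t,ai}\,c\,e_{bj,\bar t}=u_{k,i}c_{ab}u_{k,j}^*$. Therefore, uniformly in $c\in C$,
$$\nu'_{k+1}(c)=\sum_{a,b}\Bigl(\sum_i\tilde e_{ai,\bar t}\,v_{k,i}\Bigr)\lambda_k(c_{ab})\Bigl(\sum_jw_{k,j}\,\tilde e_{\bar t,bj}\Bigr)+O(1).$$
The two sums in brackets are lifts of $e_{a,\bar s}$ and $e_{\bar s,b}$. They differ from $\tilde e_{a,\bar s}$ and $\tilde e_{\bar s,b}$ by elements of $X$ which do not depend on $c$. This proves \eqref{claim}.

Taking $C'=C$ in \eqref{claim}, we see that there is $k(C)$ such that the sections $\nu_k$, $k\geq k(C)$, have finite defect and differ from one another by bounded maps. Put $\lambda_C=\nu_{k(C)}$. The general case of \eqref{claim} shows that this family is coherent.
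\end{proof}

Suppose now that a coherent family $(\lambda_C)$ is given. Call a countable family $(z_j)$ in $E$ \emph{bounded} if there are $r\in\mathbb N$ and $C\in\mathfrak C$ such that $q(z_j)/r\in C$ for all $j$ and
$$\sup_j\|z_j-r\lambda_C(q(z_j)/r)\|<\infty.$$
The last condition does not depend on $C$, by coherence. It does not depend on $r$, because $m\lambda_C(c/m)-\lambda_C(c)$ is bounded on $C$ for every $m\in\mathbb N$. Since the defects are finite, the bounded families with a given index set form a ring. This ring contains the constant families, and $q$ maps it onto the ring of norm bounded families in $\M$. A family in $X$ is bounded exactly when it is norm bounded.

Let $J$ be the $C^*$-algebra of norm bounded sequences in $\M$ which tend to zero in the strong$^*$ topology. We use the following factorization \cite[Lemma 1.4.4, Proposition 1.4.5]{Ped}. If $u_1,\dots,u_n\in J$ and $a=\sum_iu_iu_i^*$, then the norm limits
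\begin{equation}\label{fact}
u_i'=\lim_{m\to\infty}a^{1/4}(a+1/m)^{-1/2}u_i
\end{equation}
exist in $J$, and $u_i=a^{1/4}u'_i$, $\|u_i'\|\leq\|a\|^{1/4}$. Clearly $\sum_iu_iv_i=0$ implies $\sum_iu'_iv_i=0$. The use of this property below is borrowed from the proof of excision for $C^*$-algebras \cite{SW}.

Fix a free ultrafilter $\omega$ on $\mathbb N$. For a bounded sequence $(\xi_j)$ in $X$, let $\lim_\omega\xi_j$ be its ultraweak limit along $\omega$.

\begin{lemma}\label{lim}
Suppose that $E$ has a coherent family of sections. Let $\mathcal E$ be the ring of bounded sequences $z=(z_j)$ in $E$ for which $q(z_j)$ converges in the strong$^*$ topology. There is a ring homomorphism $L:\mathcal E\to E$ such that

(i). $L$ is the identity on constant sequences;

(ii). $qL(z)=\lim_jq(z_j)$ for all $z\in\mathcal E$;

(iii). $L(\xi)=\lim_\omega\xi_j$ for all $\xi\in\ell^\infty(X)$.
\end{lemma}
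\begin{proof}
Put
$$\mathcal J=\{z\in\mathcal E:q(z)\in J\},\qquad X_0=\{\xi\in\ell^\infty(X):\lim\nolimits_\omega\xi_j=0\}.$$
Both are ideals of $\mathcal E$, since $J\ell^\infty(X)+\ell^\infty(X)J\subset X_0$. Let $\mathcal J^2$ be the set of finite sums of products of two elements of $\mathcal J$, and consider the ideal $\mathcal I=\mathcal J^2+X_0$.

We first show that $\mathcal I\cap\ell^\infty(X)=X_0$. Let $\hat u_i,\hat v_i\in\mathcal J$ have images $u_i,v_i\in J$, and suppose that $\sum_iu_iv_i=0$. Take $u_i'$ from \eqref{fact}, put $h=a^{1/4}$, and choose lifts $\hat h,\hat u'_i\in\mathcal J$. The sequences
$$\xi_i=\hat u_i-\hat h\hat u'_i,\qquad\eta=\sum_i\hat u'_i\hat v_i$$
lie in $\ell^\infty(X)$. Consequently
$$\sum_i\hat u_i\hat v_i=h\eta+\sum_i\xi_iv_i\in X_0,$$
as required.

Identify $E$ with the constant sequences. A constant sequence in $\mathcal I$ lies in the kernel of $q$, hence in $X_0$, hence is zero. On the other hand, $\mathcal E=E+\mathcal J$. Every element of $J$ is a product of two elements of $J$, so $\mathcal J=\mathcal J^2+\ell^\infty(X)$. Finally, $\ell^\infty(X)=X+X_0$. Thus $\mathcal E=E\oplus\mathcal I$. The projection $L$ onto the first summand has the stated properties.
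\end{proof}

We can now prove the automatic continuity theorem.

\begin{theorem}\label{main}
Assume OCA. If $\M$ satisfies $(*)$, then every extension of $\M$ by $\M$ is bounded.
\end{theorem}
\begin{proof}
Take the coherent family from Proposition \ref{coh} and the homomorphism $L$ from Lemma \ref{lim}. The ball $\M_1$ is separable and metrizable in the strong$^*$ topology. Fix a dense set $C_0\in\mathfrak C$. For each $x\in\M_1$ choose a sequence $c_j(x)\in C_0$ which converges to $x$, and put
$$\lambda(x)=L\bigl((\lambda_{C_0}(c_j(x)))_j\bigr).$$
This is a section over $\M_1$.

Let $(x^m)$ be any sequence in $\M_1$. By \eqref{fact}, $c_j(x^m)-x^m=u^m_jv^m_j$, where $u^m,v^m\in J$ have norm at most $2$. Choose $C\in\mathfrak C$ containing all $x^m$, $u^m_j/2$ and $v^m_j/2$. The elements
$$\xi^m_j=\lambda_{C_0}(c_j(x^m))-\lambda_C(x^m)-4\lambda_C(u^m_j/2)\lambda_C(v^m_j/2)$$
belong to $X$. They form a bounded family indexed by the pairs $(m,j)$, so $\sup_{m,j}\|\xi^m_j\|<\infty$. Fix $m$ and apply $L$. By Lemma \ref{lim}(ii), the last term goes into $X^2=0$. Hence
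$$\lambda(x^m)=\lambda_C(x^m)+\lim\nolimits_\omega\xi^m_j,$$
and the sequence $(\lambda(x^m))_m$ is bounded.

It follows that $\lambda(x^my^m)-\lambda(x^m)\lambda(y^m)$ is a norm bounded sequence in $X$ for all sequences $(x^m),(y^m)$ in $\M_1$. The same holds for $\lambda(x^m+y^m)-\lambda(x^m)-\lambda(y^m)$, provided that $x^m+y^m\in\M_1$. Therefore $\lambda$ has finite defect.
\end{proof}

\section{Splitting of bounded extensions of an injective algebra}

In this section $\M$ satisfies $(*)$, $E$ is an extension of $\M$ by $X=\M$, and $\lambda$ is a section over $\M_1$ whose defect is at most $N$, where $N>0$. No additional axioms are needed until Corollary \ref{vanish}. The symbol $O(N)$ stands for an element of $X$ whose norm is at most an absolute constant times $N$.

\begin{lemma}\label{fd}
Let $A\subset\M$ be a finite-dimensional unital $*$-subalgebra, and let $A^0$ be the $\mathbb Q(i)$-span of a system of matrix units of $A$. Let $\pi_0:A^0\to E$ be a unital ring homomorphism with $q\pi_0=\mathrm{id}$. Then there is $\xi\in X$ such that
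$$\lambda(c)=\pi_0(c)+[\xi,c]+O(N)\qquad(c\in A^0\cap\M_1).$$
\end{lemma}
\begin{proof}
Put $C=A^0\cap\M_1$ and $\psi=\lambda-\pi_0:C\to X$. Whenever the arguments belong to $C$, we have
\begin{equation}\label{quasi}
\begin{split}
&\|\psi(x+y)-\psi(x)-\psi(y)\|\leq N,\\
&\|\psi(xy)-x\psi(y)-\psi(x)y\|\leq N.
\end{split}
\end{equation}
In particular, $\|\psi(\one)\|\leq N$.

We first check that $\psi$ is bounded. Fix a denominator $l$, and let $\kappa$ be the maximum of $\|\psi(t\one)\|$ over $t\in l^{-1}\mathbb Z\cap[0,1/2]$. Writing $1=t+(1-t)$, we get $\|\psi(t\one)\|\leq\kappa+2N$ for all $t\in l^{-1}\mathbb Z\cap[0,1]$. Doubling a point at which the maximum is attained gives $2\kappa\leq\kappa+3N$. Hence $\|\psi(t\one)\|\leq5N$ for all rational $t\in[0,1]$. Every $c\in C$ is a sum of a fixed number $n$ of terms $tb$, where $t\in[0,1]$ is rational and $b$ is a matrix unit multiplied by $\pm1$ or $\pm i$. All partial sums of the corresponding expansion of $c/n$ lie in $C$. Thus \eqref{quasi} shows that $K=\sup_C\|\psi\|$ is finite.

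Choose an integer $m\geq\max(1,K/N)$. If $x\in C$ and $\|x\|\leq1/m$, then $\|\psi(mx)-m\psi(x)\|\leq mN$, and so $\|\psi(x)\|\leq2N$. Therefore
\begin{equation}\label{cont}
\|\psi(c)-\psi(c')\|\leq3N\qquad(c,c'\in C,\ \|c-c'\|\leq1/m).
\end{equation}

Let $G$ be the unitary group of $A$ with its normalized Haar measure. Choose a Borel map $r:G\to C$ with finite range such that $\|r(u)-u\|\leq1/(3m)$, and put
$$\xi=\int_G\psi(r(u))u^*\,du.$$
Then $\|\xi\|\leq K\leq mN$. For $u,v\in G$ we have $\|r(vu)-r(v)r(u)\|\leq1/m$. By the invariance of the measure, \eqref{cont} and \eqref{quasi},
\begin{align*}
\xi v=\int_G\psi(r(vu))u^*\,du&=\int_G\bigl(\psi(r(v))r(u)+r(v)\psi(r(u))\bigr)u^*\,du+O(N)\\
&=\psi(r(v))+v\xi+O(N).
\end{align*}
Every $c\in C$ has the form $(v_1+v_2)/2$ with $v_1,v_2\in G$. Using \eqref{cont} and \eqref{quasi} once more, we obtain
$$\psi(c)=\tfrac12\psi(r(v_1))+\tfrac12\psi(r(v_2))+O(N)=[\xi,c]+O(N).\qedhere$$
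\end{proof}

\begin{theorem}\label{split}
If $\M$ is injective and satisfies $(*)$, then every bounded extension of $\M$ by $\M$ splits.
\end{theorem}
\begin{proof}
The algebra $\M$ is generated by an increasing sequence of finite-dimensional unital $*$-subalgebras $A_n$ (\cite{Con}, \cite[Ch.~XVI]{Tak}). Choose their matrix units so that $A_n^0\subset A^0_{n+1}$, and put $A^0=\bigcup_nA_n^0$. Lemma \ref{lift} gives a homomorphic lifting $\pi_0:A^0\to E$. Let $\xi_n$ be given by Lemma \ref{fd} for $A_n$. For each $c\in A^0$ the sequence $[\xi_n,c]$ is bounded, so we may put
$$\pi(c)=\pi_0(c)+\lim\nolimits_\omega[\xi_n,c].$$
The second term is a derivation from $A^0$ into $X$. Hence $\pi$ is a ring homomorphism, and $\pi-\lambda$ is bounded on $A^0\cap\M_1$.

The restrictions of $\lambda$ form a coherent family. With respect to it, $\pi$ maps norm bounded sequences in $A^0$ to bounded sequences in $E$. Let $L$ be given by Lemma \ref{lim}. For $x\in\M$ choose, by the Kaplansky density theorem, a bounded sequence $c_j\in A^0$ which converges to $x$ in the strong$^*$ topology, and put
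$$\widehat\pi(x)=L\bigl((\pi(c_j))_j\bigr).$$

To see that $\widehat\pi$ is well defined, suppose that $c=(c_j)\in J$. By \eqref{fact}, $c=uv$ with $u,v\in J$, where $u_j$ and $v_j$ belong to any $A_n$ containing $c_j$. Perturbing $u$ and $v$ by sequences which tend to zero in norm, we obtain $u',v'\in J$ with entries in $A^0$ such that $\|c_j-u'_jv'_j\|\leq j^{-2}$. Then
$$c_j=u'_jv'_j+(j^{-1}\one)\cdot j(c_j-u'_jv'_j)$$
exhibits $c$ as a sum of two products of elements of $J$ with entries in $A^0$. The homomorphism $L\pi$ maps each of the four factors into $X$. Hence it maps $c$ into $X^2=0$.

Since $L$ and $\pi$ are ring homomorphisms, so is $\widehat\pi$. By Lemma \ref{lim}(ii), $q\widehat\pi=\mathrm{id}$.
\end{proof}

Combining Theorems \ref{main} and \ref{split}, we obtain the vanishing theorem.

\begin{corollary}\label{vanish}
Assume OCA. If $\M$ is injective and satisfies $(*)$, then $H^2(\M,\M)=0$.
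\end{corollary}

\section{Non-split extensions of $\M$ and $LS(\M)$}

The extensions in this section are glued from split ones. Let $Y$ be $\M$ or $LS(\M)$. Suppose that $\M$ is the union of an increasing chain of unital subalgebras $B_\alpha$, $\alpha<\omega_1$, and that derivations $d_{\alpha\beta}:B_\alpha\to Y$, $\alpha\leq\beta$, satisfy
$$d_{\alpha\gamma}=d_{\alpha\beta}+d_{\beta\gamma}\quad\text{on }B_\alpha\qquad(\alpha\leq\beta\leq\gamma).$$
Let $E_\alpha=B_\alpha\oplus Y$ with the product \eqref{prod} for $\Phi=0$. The maps $(x,\xi)\mapsto(x,\xi+d_{\alpha\beta}(x))$ are compatible embeddings of $E_\alpha$ into $E_\beta$. Their direct limit $E$ is an extension of $\M$ by $Y$. The homomorphisms $\pi_\alpha:B_\alpha\to E$ given by $x\mapsto(x,0)\in E_\alpha$ satisfy
\begin{equation}\label{glue}
\pi_\alpha=\pi_\beta+d_{\alpha\beta}\quad\text{on }B_\alpha.
\end{equation}

To produce the derivations we need almost central elements. The next lemma is a version of the construction of quasicentral approximate units \cite{Arv}.

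\begin{lemma}\label{qc}
Let $\varphi$ be a normal state on a von Neumann algebra $\M$, let the projections $p_m\in\M$ tend to zero strongly, let $F\subset\M$ be finite, and let $\varepsilon>0$. Then there are $m$ and $a\in\M$ such that
$$0\leq a\leq\one,\quad a\geq p_m-\varepsilon\one,\quad\varphi(a)\leq\varepsilon,\quad\|[a,x]\|\leq\varepsilon\ \ (x\in F).$$
\end{lemma}
\begin{proof}
We may assume that $F$ consists of unitaries, $F=F^*$ and $\one\in F$. Take an integer $n>2/\varepsilon$ and put $\delta=\varepsilon/(2n)$. The function $g(t)=t/(t+\delta)$ is operator monotone on $[0,\infty)$, and $g(t)\geq t-\delta$ on $[0,1]$. Define
$$h_0=p_m,\qquad h_{j+1}=g\Bigl(\sum_{u\in F}uh_ju^*\Bigr),\qquad a=\frac1n\sum_{j=0}^{n-1}h_j.$$
Then $0\leq h_j\leq\one$ and $h_{j+1}\geq uh_ju^*-\delta\one$ for $u\in F$. Hence $a\geq p_m-n\delta\one$ and $uau^*\leq a+(1/n+\delta)\one$. Applying the last inequality to both $u$ and $u^*$, we get $\|[a,u]\|\leq\varepsilon$. Finally, $g(t)\leq t/\delta$, so each $h_j$ tends to zero ultraweakly as $m\to\infty$. Thus $\varphi(a)\leq\varepsilon$ for large $m$.
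\end{proof}

Let $\M$ satisfy $(*)$. We treat three cases simultaneously:
\begin{itemize}
\item[(a)] $Y=\M$;
\item[(b)] $\M$ is properly infinite and $Y=LS(\M)$;
\item[(c)] $\M$ is a McDuff factor of type $II_1$ and $Y=LS(\M)$.
\end{itemize}
Here a McDuff factor is one of the form $\mathcal N\overline\otimes\mathcal R$, where $\mathcal R$ is the hyperfinite $II_1$ factor. Let $\|\cdot\|_0$ be the operator norm in cases (a) and (b), and the $L^2(\tau)$-norm in case (c). A series in $\M$ which converges absolutely in $\|\cdot\|_0$ has a sum in $Y$.

For a countable unital $\mathbb Q$-subalgebra $B\subset\M$ we define an additive group $\mathfrak D(B)$ of maps $B\cap\M_1\to Y$. In case (a) it consists of the maps $d$ for which $d(xy)-xd(y)-d(x)y$ is bounded on $B\cap\M_1$. In cases (b) and (c) it consists of the restrictions of derivations $B\to Y$.

\begin{lemma}\label{noext}
In each of the three cases there is a countable unital $\mathbb Q$-subalgebra $B_0\subset\M$ with the following property. For every countable set $S$ with $B_0\subset S\subset\M$ there are a sequence $(a_n)$ in $\M$ and a countable $\mathbb Q$-subalgebra $B\supset B_0$ of $\M$ such that

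(i). $\sum_n\|[a_n,x]\|_0<\infty$ for all $x\in S$;

(ii). the map $d=\sum_n[a_n,\cdot\,]$ on $B_0\cap\M_1$ has no extension in $\mathfrak D(B)$.
\end{lemma}
\begin{proof}
Write $S=\{x_1,x_2,\dots\}$.

In case (c), take the standard Pauli system $(\sigma_k,\rho_k)$ of $\mathcal R=\bigotimes_kM_2(\mathbb C)$, and let $B_0$ be generated by it. Since $\|[\sigma_k,x]\|_0\to0$ for every $x\in\M$, there are $k_1<k_2<\cdots$ such that $a_n=4^n\sigma_{k_n}$ satisfies (i). Let $B$ be generated by $B_0$ and $y=\sum_n2^{-n}\rho_{k_n}$. We have
$$d(\sigma_{k_n})=0,\qquad d(2^{1-n}\rho_{k_n})=2^{n+2}\sigma_{k_n}\rho_{k_n}.$$
By Lemma \ref{pauli}, $d$ does not extend to a derivation on $B$.

Consider cases (a) and (b). Write $f_n$ for $f_s$ with $s=0^n$, $n\geq1$. Let $B_0$ contain all $f_n$ and be such that $B_0\cap\M_1$ is strong$^*$ dense in $\M_1$. Let $p_{n,m}=e_{b,b}$, where $b$ is the word $0^n20^m2$. For fixed $n$ these are pairwise orthogonal subprojections of $f_n$, so they tend to zero strongly. In case (a), let $\varphi_n$ be any normal state with $\varphi_n(f_n)=1$. In case (b), fix a faithful normal state $\varphi$ and isometries $v_n$ with $v_nv_n^*=f_n$, and put $\varphi_n=\varphi(v_n^*\,\cdot\,v_n)$.

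We choose $a_n$ and contractions $y_n\in f_nB_0f_n$ by induction. Put
$$R_n=n\Bigl(1+2\sum_{j<n}\|a_j\|\Bigr),\qquad\varepsilon=2^{-n-3}/R_n.$$
Apply Lemma \ref{qc} to $\varphi_n$, the sequence $(p_{n,m})_m$ and the set
$$F=\{x_1,\dots,x_n,y_1,\dots,y_{n-1}\}.$$
It gives $a$ and $p=p_{n,m}$. Put $a_n=R_na$ and $h=f_naf_n$. Then $h\geq p-\varepsilon f_n$ and $\varphi_n(h)\leq\varepsilon$.

In case (a), the spectral projection of $h$ in $f_n\M f_n$ corresponding to $[0,1/4]$ is non-zero. As $p$ has central support $\one$, there is a non-zero partial isometry $u$ such that $e=u^*u$ lies under this spectral projection and $uu^*\leq p$. Then
$$u^*[h,u]e=u^*hu-ehe\geq(3/4-\varepsilon)e,$$
so $\|[h,u]\|>1/2$. In case (b), take $u$ with $u^*u=f_n$ and $uu^*=p$. Then $\varphi_n(u^*[h,u])\geq1-2\varepsilon$, whence $\varphi_n([h,u]^*[h,u])>1-5\varepsilon$. By density, there is a contraction $y_n\in f_nB_0f_n$ such that $g_n=[h,y_n]$ satisfies
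$$\|g_n\|>1/2\ \text{ in case (a)},\qquad\varphi_n(g_n^*g_n)>1-2^{-n}\ \text{ in case (b)}.$$
Note that $\|g_n\|\leq1$, since $0\leq h\leq\one$.

Condition (i) holds by the choice of $\varepsilon$. Estimating the terms of $d(y_n)$ with $j<n$ and with $j>n$ separately, we also get
\begin{equation}\label{big}
\|R_n^{-1}f_nd(y_n)f_n-g_n\|\leq1/n.
\end{equation}
Let $B$ be generated by $B_0$ and $y=\sum_ny_n$. Suppose that $d$ has an extension in $\mathfrak D(B)$, and let $w\in Y$ be its value at $y$. Apply the Leibniz rule to $f_n=f_n^2$ and to $y_n=f_ny$, and multiply by $f_n$ on both sides. It follows that
$$f_nd(y_n)f_n-f_nwf_n$$
is bounded in $n$ in case (a), and is zero in case (b). In case (a) this contradicts \eqref{big}, since $R_n\to\infty$.

In case (b), \eqref{big} shows that $w_n=R_n^{-1}v_n^*wv_n$ is a bounded sequence in $\M$ and that $w_n^*w_n\to\one$ strongly. To reach a contradiction, we find a central projection $z\neq0$ with $w_nz\to0$ strongly. Choose $z\neq0$ so that $wz$ is measurable. The spectral projections $r_t=\chi_{(t,\infty)}(|wz|)$ are finite for large $t$ and decrease to zero. If one of them is zero, then $\|w_nz\|\to0$. Otherwise there is a normal semifinite trace $\tau$ on $\M$ with $0<\tau(r_t)<\infty$ for some $t$. Decreasing $z$, we may assume that $\tau$ is faithful on $z\M$. Put $t_n=R_n^{1/2}$, and let $s_n\leq z$ be the right support of $r_{t_n}v_n$. Then $\tau(s_n)\leq\tau(r_{t_n})\to0$, so $s_n\to0$ strongly. Also $\|w_n(z-s_n)\|\leq t_n/R_n\to0$. Hence $w_nz\to0$ strongly.
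\end{proof}

\begin{theorem}\label{ch}
Assume CH, and let $\M$ satisfy $(*)$.

(i). There is an extension of complex algebras of $\M$ by $\M$ which is not bounded. In particular, $H^2(\M,\M)\neq0$.

(ii). If $\M$ is properly infinite or is a McDuff factor of type $II_1$, then $H^2(LS(\M),LS(\M))\neq0$.
\end{theorem}
\begin{proof}
We work in one of the cases (a)--(c), with $B_0$ as in Lemma \ref{noext}. The sets $\M$ and $Y$ have the cardinality of the continuum. By CH, we can write $\M=\{x_\alpha:\alpha<\omega_1\}$ and list all maps $B_0\cap\M_1\to Y$ as $F_\alpha$, $\alpha<\omega_1$.

We construct an increasing chain of countable $\mathbb Q$-subalgebras $B_\alpha$ and sequences $a^\alpha=(a^\alpha_n)$ in $\M$, starting with $B_0$ and $a^0=0$, such that
\begin{equation}\label{l1}
\sum_n\|[a^\beta_n-a^\alpha_n,x]\|_0<\infty\qquad(\alpha<\beta,\ x\in B_\alpha).
\end{equation}
Put $d_{\alpha\beta}(x)=\sum_n[a^\beta_n-a^\alpha_n,x]$ for $x\in B_\alpha$. We also require that $x_\alpha\in B_{\alpha+1}$ and that
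\begin{equation}\label{diag}
F_\alpha+d_{0,\alpha+1}\ \text{ has no extension in }\mathfrak D(B_{\alpha+1}).
\end{equation}

Given $B_\alpha$ and $a^\alpha$, apply Lemma \ref{noext} to $S=B_\alpha$ to obtain $a=(a_n)$, $B$ and $d$. Let $B_{\alpha+1}$ be generated by $B_\alpha$, $B$ and $x_\alpha$. Both choices $a^{\alpha+1}=a^\alpha$ and $a^{\alpha+1}=a^\alpha+a$ satisfy \eqref{l1}. The corresponding maps $F_\alpha+d_{0,\alpha+1}$ differ by $d$. As $\mathfrak D(B_{\alpha+1})$ is a group, at least one choice satisfies \eqref{diag}.

Let $\beta$ be a limit ordinal. Put $B_\beta=\bigcup_{\alpha<\beta}B_\alpha$, choose $\alpha_1<\alpha_2<\cdots$ with supremum $\beta$, and enumerate each $B_{\alpha_i}$. By \eqref{l1}, there are $n_1<n_2<\cdots$ such that
$$\sum_{n\geq n_j}\|[a^{\alpha_j}_n-a^{\alpha_i}_n,x]\|_0\leq2^{-j}$$
whenever $i\leq j$ and $x$ is among the first $j$ elements of $B_{\alpha_i}$. Put $a^\beta_n=a^{\alpha_j}_n$ for $n_j\leq n<n_{j+1}$, and $a_n^\beta=0$ for $n<n_1$. Then \eqref{l1} holds for each pair $(\alpha_i,\beta)$. By the triangle inequality it holds for all pairs $(\alpha,\beta)$.

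The formula for $d_{\alpha\beta}$ defines a complex-linear derivation on the complex span of $B_\alpha$. Gluing over these spans, we obtain an extension $E$ of complex algebras of $\M$ by $Y$. Suppose that $\lambda$ is a section over $\M_1$ of finite defect in case (a), or a ring homomorphism splitting $E$ in cases (b) and (c). Then $\lambda-\pi_\beta$ defines an element of $\mathfrak D(B_\beta)$ for every $\beta$. Choose $\alpha$ with $\lambda-\pi_0=F_\alpha$ on $B_0\cap\M_1$. By \eqref{glue}, the map $\lambda-\pi_{\alpha+1}$ extends $F_\alpha+d_{0,\alpha+1}$, contrary to \eqref{diag}.

Case (a) proves (i). Cases (b) and (c), together with Lemma \ref{ore}, prove (ii).
\end{proof}

The last result of this section shows that separability of the predual cannot be omitted from Corollary \ref{vanish}. It uses no additional axioms.

\begin{theorem}\label{zfc}
Let $\M$ be the injective $II_1$ factor $\bigotimes_{\gamma<\omega_1}(M_2(\mathbb C),\mathrm{tr})$, or the tensor product of this factor with $B(\ell^2)$. Then
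$$H^2(\M,\M)\neq0\quad\text{and}\quad H^2(LS(\M),LS(\M))\neq0.$$
\end{theorem}
\begin{proof}
Let $(\sigma_\gamma,\rho_\gamma)_{\gamma<\omega_1}$ be the standard Pauli system. Let $B_\alpha$ be the von Neumann subalgebra generated by the tensor factors with $\gamma<\alpha$, together with $B(\ell^2)$ in the second case. Then $\M=\bigcup_{\alpha<\omega_1}B_\alpha$. There are injections $c_\alpha:\alpha\to\mathbb N$ such that, for $\alpha<\beta$, the maps $c_\alpha$ and $c_\beta$ agree at all but finitely many points of $\alpha$ (see the construction of an Aronszajn tree in \cite[Ch.~II, \S5]{Kun}). The finite sums
$$d_{\alpha\beta}(x)=\sum_{\gamma<\alpha}(c_\beta(\gamma)-c_\alpha(\gamma))[\sigma_\gamma,x],\qquad x\in B_\alpha,$$
define derivations into $\M$. They can be glued, because $\sigma_\gamma$ commutes with $B_\alpha$ for $\gamma\geq\alpha$. Let $E$ be the resulting extension by $Y$, where $Y$ is $\M$ or $LS(\M)$.

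Suppose that $\pi$ splits $E$. Then $D_\beta=\pi-\pi_\beta$ is a derivation on $B_\beta$. By \eqref{glue}, for $\gamma<\beta$ we have
$$D_\beta(\sigma_\gamma)=w'_\gamma,\qquad D_\beta(\rho_\gamma)=w_\gamma+2c_\beta(\gamma)\sigma_\gamma\rho_\gamma,$$
where $w_\gamma,w'_\gamma\in Y$ do not depend on $\beta$. For some $N$, the inequalities $\mu_{1/10}(w_\gamma)\leq N$ and $\mu_{1/10}(w'_\gamma)\leq N$ hold for uncountably many $\gamma$. Choose $\beta$ above infinitely many of these $\gamma$. Since $c_\beta$ is injective, we can select among them distinct $\gamma_n<\beta$ with $c_\beta(\gamma_n)\geq4^n$. Lemma \ref{pauli}, applied to $y=\sum_n2^{-n}\rho_{\gamma_n}\in B_\beta$, gives
$$2^{n+2}\leq\mu_{1/2}\bigl(D_\beta(2^{1-n}\rho_{\gamma_n})-2^{1-n}w_{\gamma_n}\bigr)\leq2\mu_{1/10}(D_\beta(y))+3N$$
for all $n$, which is impossible. Thus $H^2(\M,Y)\neq0$, and it remains to apply Lemma \ref{ore}.
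\end{proof}

\section{Applications to the Hochschild cohomology of factors}

Every infinite-dimensional factor with separable predual satisfies $(*)$. Theorems \ref{main} and \ref{ch} and Corollary \ref{vanish} therefore give the following independence result.

\begin{corollary}\label{indep}
Let $\M$ be an infinite-dimensional factor with separable predual. Each of the following statements is true under OCA and false under CH, and so is independent of ZFC:

(i). every extension of $\M$ by $\M$ is bounded;

(ii). $H^2(\M,\M)=0$, in the case when $\M$ is injective;

(iii). $H^2(LS(\M),LS(\M))=0$, in the case when $\M$ is injective and of type $I_\infty$ or $III$.
\end{corollary}

By \cite{Ger}, it follows that under OCA every formal deformation of the ring $B(\ell^2)$ is trivial, and the same holds for the other injective factors in Corollary \ref{indep}.

We turn to complex-bilinear cocycles. Let $\Der(\mathbb C)$ be the group of derivations of the field $\mathbb C$. It is non-zero, since a derivation can be prescribed arbitrarily on a transcendence basis.

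\begin{proposition}\label{wild}
Let $\M$ be an infinite-dimensional factor, and let $\mathcal A$ be $\M$ or $LS(\M)$. Then there is an exact sequence
$$0\longrightarrow\Der(\mathbb C)\longrightarrow H^2_{\mathbb C}(\mathcal A,\mathcal A)\longrightarrow H^2(\mathcal A,\mathcal A).$$
In particular, $H^2_{\mathbb C}(\mathcal A,\mathcal A)\neq0$.
\end{proposition}
\begin{proof}
The kernel of the last map consists of the extensions of complex algebras which split as rings. Such an extension is the ring $\mathcal A\oplus\mathcal A$ with the product \eqref{prod} for $\Phi=0$, together with an embedding of $\mathbb C$ into its centre which lifts $t\mapsto t\one$. The centre of $\mathcal A$ is $\mathbb C\one$. Hence these embeddings are exactly the maps $t\mapsto(t\one,\partial(t)\one)$ with $\partial\in\Der(\mathbb C)$. The sum of extensions corresponds to the sum of derivations. The extension defined by $\partial$ is trivial if and only if there is a derivation $D:\mathcal A\to\mathcal A$ with $D(t\one)=\partial(t)\one$.

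Suppose that such a $D$ exists and $\partial\neq0$. Then $\partial$ is unbounded on every disc centred at zero, since otherwise it would be continuous and would vanish on the dense subfield $\mathbb Q(i)$. Let $(\sigma_n,\rho_n)$ be a Pauli system in $\M$. Write $\ell(w)=\|w\|$ if $\mathcal A=\M$, and $\ell(w)=\mu_{1/10}(w)$ otherwise. Choose $t_n\in\mathbb C$ with
$$|t_n|\leq2^{-n},\qquad|\partial(t_n)|\geq n+\ell(D(\sigma_n))+\ell(D(\rho_n)),$$
and put $y=\sum_nt_n\rho_n$. Since $2\partial(t_n)\rho_n=D(2t_n\rho_n)-2t_nD(\rho_n)$, Lemma \ref{pauli} gives
$$2|\partial(t_n)|\leq2\ell(D(y))+2\ell(D(\sigma_n))+\ell(D(\rho_n)).$$
Thus $n\leq\ell(D(y))$ for all $n$, a contradiction.
\end{proof}

So the complex-linear form of the theorem of \cite{BCS,BCS2,BKS} fails in degree two for every infinite-dimensional factor, already in ZFC. Corollary \ref{vanish} and Theorem \ref{ch}(i) show that, for injective factors, ZFC does not decide whether the derivations of $\mathbb C$ account for all of $H^2_{\mathbb C}(\M,\M)$.

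\begin{corollary}\label{complex}
Let $\M$ be an infinite-dimensional injective factor with separable predual. The embedding $\Der(\mathbb C)\to H^2_{\mathbb C}(\M,\M)$ is an isomorphism under OCA, and is not surjective under CH.
\end{corollary}

Two questions in degree two are not settled here. A section of finite defect need not be additive, so the theorem of \cite{OAI} does not apply directly to bounded extensions, and we have not removed injectivity from Corollary \ref{vanish}. For factors of type $II$ with separable predual, we do not know whether OCA implies $H^2(LS(\M),LS(\M))=0$.

\end{document}
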